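\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bN{\mathbb{N}}
\def\bE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\Tr{\mathrm{Tr}\,}
\def\id{\mathrm{id}}
\def\err{\mathrm{err}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\eps{\varepsilon}
\def\ffi{\varphi}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\allowdisplaybreaks

\centerline{\LARGE Approximate reversibility in von Neumann algebras}
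\medskip
\centerline{\LARGE and one-shot quantum state redistribution}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the loss of relative entropy under a quantum channel bounds the amount of
classical randomness that the channel has to forget. On the states that lose at most $\delta$,
any channel between von Neumann algebras is, up to an error $\eps$ and a lossless encoding of
its output, an average of $n$ lossless channels, where
$\log n\le16\delta/\eps^2+O(\log(2/\eps))$. If $\delta$ is below a threshold depending only on
$\eps$, then $n=1$ suffices. Consequently, a single copy of a quantum state can be
redistributed with $O(I(R:C|B)/\eps^2+\log(2/\eps))$ bits of communication, whatever the
dimensions, and approximate quantum Markov chains need no communication at all. The worst-case
leading constant is determined within a factor of two. A direct sum theorem for bounded-round
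quantum communication complexity follows.

\bigskip\noindent
{\it Keywords and phrases:}
Relative entropy, reversibility, relative modular operator, correspondence, conditional mutual
information, state redistribution, direct sum theorem.

\bigskip\noindent
{\it Mathematics Subject Classification 2020:} 81P45, 46L10, 46L53, 46L54, 94A17, 68Q11
\end{abstract}

\section{Introduction}

Quantum divergences cannot increase under a channel, and much of their theory concerns what
happens when they fail to decrease. Let $\Phi:N\to M$ be a \emph{channel}, i.e., a normal unital
completely positive map between von Neumann algebras, and fix a normal state $\sigma$ on $M$.
For a normal state $\rho$ with finite relative entropy $D(\rho\|\sigma)$ consider the \emph{loss}
\begin{align}\label{F-1.1}
\delta(\rho):=D(\rho\|\sigma)-D(\rho\circ\Phi\|\sigma\circ\Phi)\ge0.
\end{align}
Petz \cite{Pe} proved that $\delta(\rho)=0$ if and only if $\Phi$ is \emph{reversible} on
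$\{\rho,\sigma\}$. For matrices the reason is visible in a structure theorem \cite{KI,HJPW}: on
such states $\Phi$ only exchanges redundant tensor factors for other ones. Hiai \cite{Hi1}
developed the theory of standard $f$-divergences in general von Neumann algebras and singled out
reversibility as its main problem. Equality conditions have since been obtained for many
divergences, and even for merely positive maps \cite{Hi2,HJ,JL}.

The case $\delta(\rho)>0$ is less well understood. Following Fawzi and Renner \cite{FR}, it was
shown that $\rho$ can be recovered from $\rho\circ\Phi$ with squared fidelity at least
$e^{-\delta(\rho)}$; see \cite{JRSWW} and, for von Neumann subalgebras, \cite{FHSW}. This leaves
two questions. The first is whether a small loss forces any structure. The obvious guess is
false, since approximate quantum Markov chains can be far from all exact ones \cite{ILW,CSW}.
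The second is what $\delta(\rho)$ measures, for a single copy of the system, when it is not
small.

In this paper we answer both questions. Call a channel \emph{lossless} if it can be reversed on
all states. In Section 4 we prove that for all $\delta\ge0$ and $0<\eps<1$ there are a von
Neumann algebra $P$ and lossless channels $E_0:P\to N$ and $E_1,\dots,E_n:P\to M$ such that
\begin{align}\label{F-1.2}
d\Biggl(\rho\circ\Phi\circ E_0,\ \frac1n\sum_{j=1}^n\rho\circ E_j\Biggr)\le\eps,
\qquad\log n\le\frac{16\,\delta}{\eps^2}+4\log\frac6\eps+3,
\end{align}
simultaneously for all $\rho$ with $\delta(\rho)\le\delta$. Here $d$ is the Bures distance. Thus,
on these states, the irreversibility of $\Phi$ amounts to forgetting the classical label $j$.
We also prove that $n=1$ is possible when $\delta\le\delta_0(\eps)$, with $\delta_0(\eps)>0$
independent of the algebras, the channel and the states. This is a stable form of the structure
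theorem. In Section 5 we obtain both results for matrix algebras in a stronger form: the lossless
channels are given by isometries and finite-dimensional ancillas, and they work in the presence
of an arbitrary reference system.

Section 6 applies this to \emph{quantum state redistribution}. A pure state $\psi$ is shared by
a reference $R$, a sender holding $AC$ and a receiver holding $B$, and $C$ is to be moved to the
receiver with the help of free entanglement. For many copies the optimal rate of classical
communication is the conditional mutual information $I(R:C|B)$ \cite{DY}. For a single copy we
show that the cost $c_\eps(\psi)$ satisfies
\begin{align}\label{F-1.3}
c_\eps(\psi)\le\frac{16\,I(R:C|B)}{\eps^2}+4\log\frac6\eps+3,
\end{align}
and that $c_\eps(\psi)=0$ if $I(R:C|B)\le\delta_0(\eps)$. For large $I(R:C|B)$ the constant $16$
improves to $4+o(1)$, and it cannot be lowered below $2$. We then deduce a direct sum theorem
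for quantum protocols with a bounded number of rounds.

Without the side information $B$, bounds like \eqref{F-1.3} come from the substate theorem of
Jain, Radhakrishnan and Sen \cite{JRS}. The classical counterpart with side information is the
compression theorem of Braverman and Rao \cite{BR}. The one-shot quantum protocols in
\cite{BCT,DHO,ADJ,AJW,ABJNT} have costs given by smooth one-shot entropic quantities. A bound of
the form \eqref{F-1.3} and the resulting direct sum theorem were stated by Touchette \cite{To},
and the reduction of the latter to the former is his. His derivation of the bound passes from the
cost $H_{\max}^\eps(C|B)-H_{\min}^\eps(C|BR)$ of \cite{BCT} to $I(R:C|B)$ by means of the
substate theorem. However, that cost is not bounded by any function of $I(R:C|B)$ and $\eps$.
If $R$ and $B$ are trivial, then $I(R:C|B)=0$, while the cost is the spread of the spectrum of
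$\psi_C$, which can be arbitrarily large. The problem is raised again as open in \cite{ABJNT},
and we know of no complete earlier proof.

The proof has two parts. Section 3 concerns an analytic family of contractions on a strip. This
family underlies the recovery theorems of \cite{JRSWW,FHSW} and the recent identities for the
loss in \cite{Ya}. The recovery theorems use the far edge of the strip. We average instead over
the near edge, against an analytic kernel of width about $\eps^2/\delta$. Cauchy's theorem then
gives a single operator with two different factorizations, one from each edge. In Sections 4
and 5 we convert such a pair of factorizations into lossless channels. The idea for this step
comes from the operator space Grothendieck theorem of Pisier--Shlyakhtenko \cite{PS} and
Haagerup--Musat \cite{HM}, and from its relation to embezzlement \cite{DH} found by Regev and
Vidick \cite{RV}. That theorem loses a constant factor. We use a rectangular variant, in the
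spirit of the convex split lemma \cite{ADJ}, in which the factor tends to one as $n$ grows.

\section{Preliminaries}

\subsection{Relative modular operators}

Logarithms are natural, and inner products are linear in the second variable. We use the standard
form of $M$ on Haagerup's space $L^2(M)$, an $M$-$M$ bimodule with $J\xi=\xi^*$; see
\cite[Section 2.1 and Appendix A]{Hi1}. A normal state $\omega$ has the support $s(\omega)$ and
the vector representative $\xi_\omega=h_\omega^{1/2}$. All complex powers of a positive operator
are taken to be zero on its kernel.

In Sections 2--4 we fix a channel $\Phi:N\to M$ and a normal state $\sigma$ on $M$, and write
$\omega':=\omega\circ\Phi$. We assume that $\sigma$ and $\sigma'$ are faithful. Since
$D(\rho\|\sigma)<+\infty$ forces $s(\rho)\le s(\sigma)$, one can always arrange this by passing to
$s(\sigma)Ms(\sigma)$ and $s(\sigma')Ns(\sigma')$. The letter $\rho$ denotes a normal state on
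$M$ with $D(\rho\|\sigma)<+\infty$, not necessarily faithful.

Let $\Delta:=\Delta_{\sigma,\rho}$ be the relative modular operator. Its support is
$L^2(M)s(\rho)$, the space $M\xi_\rho+L^2(M)(1-s(\rho))$ is a core for $\Delta^{1/2}$, and
\begin{align}\label{F-2.1}
\Delta^{1/2}x\xi_\rho=\xi_\sigma xs(\rho),\qquad
\Delta^{it}\xi=(\Delta_\sigma^{it}\xi)u_t\qquad(x\in M,\ \xi\in L^2(M)).
\end{align}
Here $u_t:=h_\sigma^{it}h_\rho^{-it}\in M$ is Connes' cocycle, and $u_t^*u_t=s(\rho)$. The
convergence of the R\'enyi divergences to the relative entropy \cite[Proposition 5.3]{Hi1} means
that
\begin{align}\label{F-2.2}
\<\xi_\rho,\Delta^s\xi_\rho\>=1-sD(\rho\|\sigma)+o(s)\qquad\mbox{as $s\searrow0$}.
\end{align}
The same facts hold on $L^2(N)$ for $\Delta':=\Delta_{\sigma',\rho'}$ and
$u_t':=h_{\sigma'}^{it}h_{\rho'}^{-it}$.

For a normal state $\omega$ on $M$, the Schwarz inequality gives a contraction
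$C_\omega:L^2(N)\to L^2(M)$ that vanishes on $L^2(N)(1-s(\omega'))$ and satisfies
$$
C_\omega(y\xi_{\omega'})=\Phi(y)\xi_\omega,\qquad y\in N.
$$

\subsection{Bures distance and lossless channels}

The \emph{Bures distance} $d(\ffi,\omega)$ of two normal states is the infimum of
$\|\xi-\eta\|$ over the vectors $\xi,\eta$ that represent them in a common normal representation
\cite{Bu}. It is a metric, it does not increase under channels, and
$\frac12\|\ffi-\omega\|\le d(\ffi,\omega)\le\sqrt2$. If $\xi,\eta$ are as above and $k$ is a
contraction in the commutant, then
\begin{align}\label{F-2.3}
d(\ffi,\omega)^2\le2-2\Re\<\xi,k\eta\>\le2\|\xi-k\eta\|,
\end{align}
as one sees by comparing $\xi\oplus0$ with $k\eta\oplus(1-k^*k)^{1/2}\eta$. For density matrices,
Uhlmann's theorem (see \cite{Wa}) gives $d(\ffi,\omega)^2=2-2\|\ffi^{1/2}\omega^{1/2}\|_1$. We
will use that $d(ZZ^*,Z'Z'^*)\le\|Z-Z'\|_2$ for rectangular matrices of Hilbert--Schmidt norm
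one, and that for a probability vector $(\lambda_k)$,
\begin{align}\label{F-2.4}
d\Bigl(\bigoplus_k\lambda_k\ffi_k,\bigoplus_k\lambda_k\omega_k\Bigr)^2
=\sum_k\lambda_kd(\ffi_k,\omega_k)^2.
\end{align}

\begin{definition}\label{D-2.1}\rm
A channel $E:P\to M$ is \emph{lossless} if there is a channel $\pi:M\to P$ with
$E\circ\pi=\id_M$.
\end{definition}

Every state $\omega$ on $M$ can then be recovered from $\omega\circ E$, so $E$ preserves every
monotone divergence. In terms of density matrices, the basic example is
$\omega\mapsto U(\omega\otimes\tau)U^*$ with a fixed state $\tau$ and an isometry $U$.

\section{An analytic family of contractions}

\begin{lemma}\label{L-3.1}
There are contractions $T(z):L^2(M)\to L^2(N)$, weakly continuous in $z$ on the strip
$0\le\Re z\le1/2$ and analytic in its interior, such that
\begin{align}\label{F-3.1}
T(it)=\Delta'^{-it}C_\rho^*\Delta^{it},\qquad
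T(\tfrac12+it)=\Delta'^{-it}JC_\sigma^*J\Delta^{it},\qquad t\in\bR,
\end{align}
and
\begin{align}\label{F-3.2}
T(s)^*\Delta'^s\xi_{\rho'}=\Delta^s\xi_\rho,\qquad0<s<1/2.
\end{align}
\end{lemma}

\begin{proof}
For $y\in N$ we have $\Phi(y(1-s(\rho')))\xi_\rho=C_\rho(y(1-s(\rho'))\xi_{\rho'})=0$. Hence
$\Phi(ys(\rho'))s(\rho)=\Phi(y)s(\rho)$. Since $JC_\sigma J(\xi_{\sigma'}y)=\xi_\sigma\Phi(y)$,
it follows from \eqref{F-2.1} that
\begin{align}\label{F-3.3}
\Delta^{1/2}C_\rho\eta=(JC_\sigma J\Delta'^{1/2}\eta)s(\rho)
\end{align}
for $\eta\in N\xi_{\rho'}$. Both sides vanish on $L^2(N)(1-s(\rho'))$. As $\Delta^{1/2}$ is
closed, \eqref{F-3.3} holds on the whole domain of $\Delta'^{1/2}$.

Let $\xi$ and $\eta$ belong to spectral subspaces of $\Delta$ and $\Delta'$, respectively, for
compact subsets of $(0,+\infty)$. The function
\begin{align}\label{F-3.4}
z\longmapsto\<C_\rho\Delta'^{-\bar z}\eta,\Delta^z\xi\>
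\end{align}
is entire and bounded on the strip. By \eqref{F-3.3} its boundary values are the matrix elements
of the contractions in \eqref{F-3.1}. By the three lines theorem it is bounded by
$\|\eta\|\,\|\xi\|$ on the strip. Therefore it equals $\<\eta,T(z)\xi\>$ for a unique contraction
$T(z)$ that vanishes on $\ker\Delta$ and has range orthogonal to $\ker\Delta'$. Continuity and
analyticity extend to all vectors by uniform approximation. Finally,
$\<\Delta'^s\eta,T(s)\xi\>=\<C_\rho\eta,\Delta^s\xi\>$. Letting $\eta$ tend to $\xi_{\rho'}$
through its spectral truncations and using $C_\rho\xi_{\rho'}=\xi_\rho$, we obtain \eqref{F-3.2}.
\end{proof}

The next lemma is of Julia--Carath\'eodory type. Related estimates of the derivative at $z=0$
appear in \cite{JRSWW,FHSW}.

\begin{lemma}\label{L-3.2}
Put $F(z):=1-\Re\<\xi_{\rho'},T(z)\xi_\rho\>$. Then $F\ge0$ and
$$
\int_\bR\frac{\pi F(it)}{\sinh^2\pi t}\,dt\le\delta(\rho).
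$$
\end{lemma}

\begin{proof}
Clearly $0\le F\le2$. For $0<s<1/4$ let $\eta_s:=\Delta'^s\xi_{\rho'}-\xi_{\rho'}$ and
$\zeta_s:=T(s)\xi_\rho-\xi_{\rho'}$. Then $\|\zeta_s\|^2\le2F(s)$. Applying \eqref{F-2.2} to
$\Delta'$ at $s$ and at $2s$ gives
$$
\<\eta_s,\xi_{\rho'}\>=-sD(\rho'\|\sigma')+o(s),\qquad\|\eta_s\|^2=o(s).
$$
By \eqref{F-3.2} and \eqref{F-2.2},
$\<\xi_{\rho'}+\eta_s,T(s)\xi_\rho\>=1-sD(\rho\|\sigma)+o(s)$. Therefore,
$$
F(s)=s\delta(\rho)+o(s)+\Re\<\eta_s,\zeta_s\>\le s\delta(\rho)+o(s)+o(\sqrt s)\sqrt{F(s)},
$$
which implies that $\limsup_{s\searrow0}F(s)/s\le\delta(\rho)$.

The function $F$ is bounded, continuous and harmonic on the strip. In its Poisson representation
we may drop the non-negative contribution of the line $\Re z=1/2$, so
$$
F(s)\ge\int_\bR\frac{\sin2\pi s}{\cosh2\pi t-\cos2\pi s}\,F(it)\,dt.
$$
Divide by $s$ and apply Fatou's lemma as $s\searrow0$.
\end{proof}

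\begin{definition}\label{D-3.3}\rm
A \emph{kernel} is a probability density $p$ on $\bR$ that extends analytically to $|\Im t|<1$
and is $O(e^{-2\pi|\Re t|})$ on $|\Im t|\le1/2$. We associate with it
$$
\gamma:=\sup_{t\in\bR}\frac{p(t)\sinh^2\pi t}{\pi},\qquad
\Lambda:=\int_\bR|p(t-i/2)|\,dt,\qquad q(t):=\frac{p(t-i/2)}{\Lambda}.
$$
\end{definition}

\begin{prop}\label{P-3.4}
For every kernel $p$ we have, as weak integrals,
\begin{align}\label{F-3.5}
T_p:=\int_\bR p(t)T(it)\,dt=\Lambda\int_\bR q(t)T(\tfrac12+it)\,dt,
\end{align}
and
\begin{align}\label{F-3.6}
g:=\Re\<\xi_{\rho'},T_p\xi_\rho\>\ge1-\gamma\delta(\rho).
\end{align}
\end{prop}

\begin{proof}
For \eqref{F-3.5}, move the path of integration from $\bR$ to $\bR-i/2$. Since
$1-g=\int p(t)F(it)\,dt$, inequality \eqref{F-3.6} follows from Lemma \ref{L-3.2}.
\end{proof}

\begin{example}\label{E-3.5}\rm
(1)\enspace Let $b\ge1$ and $a:=b+1$. Integrating the series
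$\sinh^{-2}\pi t=4\sum_{k\ge1}ke^{-2\pi k|t|}$ termwise gives
$$
\int_\bR\frac{\pi\sin^2at}{\sinh^2\pi t}\,dt=\sum_{k\ge1}\frac{2a^2}{a^2+\pi^2k^2}
=a\coth a-1\ge b.
$$
Let $p$ be the normalized integrand. We have $|\sin a(t-i/2)|\le\cosh(a/2)$ and
$|\sinh\pi(t-i/2)|=\cosh\pi t$. Hence
\begin{align}\label{F-3.7}
\gamma\le1/b,\qquad\Lambda\le2\cosh^2(a/2)=1+\cosh(b+1)\le2e^b.
\end{align}

(2)\enspace The centered Gaussian density of variance $v$ is a kernel with
$\Lambda=e^{1/(8v)}$, and $\gamma\le e^{2\pi^2v}$ if $v\ge1$. So $\Lambda$ can be made arbitrarily
close to $1$.
\end{example}

\section{Approximate reversibility in von Neumann algebras}

\subsection{Two factorizations}

An $N$-$M$ \emph{correspondence} is a Hilbert space with commuting normal actions of $N$ on the
left and of $M$ on the right \cite[\S IX.3]{Ta}. A bounded map is \emph{left} (\emph{right})
\emph{modular} if it intertwines the left (right) actions.

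\begin{lemma}\label{L-4.1}
Let $p$ be a kernel. There are an $N$-$M$ correspondence $\cG_0$, an $M$-$N$ correspondence
$\cG_1$ and right modular isometries $V_0:L^2(M)\to\cG_0$, $V_1:L^2(N)\to\cG_1$, all independent
of $\rho$, with the following property. For every $\rho$ there are left modular contractions
$W_0:L^2(N)\to\cG_0$ and $W_1:L^2(M)\to\cG_1$ such that $W_0^*W_0\eta=\eta s(\rho')$ and
\begin{align}\label{F-4.1}
T_p=W_0^*V_0=\Lambda V_1^*W_1.
\end{align}
\end{lemma}

\begin{proof}
Let $\cS$ be the Stinespring $N$-$M$ correspondence, obtained from $N\odot L^2(M)$ with
$\<y_1\otimes\xi_1,y_2\otimes\xi_2\>=\<\xi_1,\Phi(y_1^*y_2)\xi_2\>$. The isometry
$v\xi:=1\otimes\xi$ is right modular. For $\omega\in\{\rho,\sigma\}$ the formula
$w_\omega(y\xi_{\omega'}):=y\otimes\xi_\omega$ defines a left modular partial isometry with
initial space $L^2(N)s(\omega')$. Its range lies in $\cS s(\omega)$, and $C_\omega^*=w_\omega^*v$.

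On the conjugate $M$-$N$ correspondence $\overline\cS$ put $\bar v\xi:=\overline{vJ\xi}$ and
$\bar w\eta:=\overline{w_\sigma J\eta}$. Then $\bar v$ is a left modular isometry, $\bar w$ is a
right modular isometry, and $JC_\sigma^*J=\bar w^*\bar v$.

Let $\theta_t$ and $\theta_t'$ be the modular groups of $\sigma$ and $\sigma'$. Set
$\cG_0:=L^2(\bR;\cS)$ and $\cG_1:=L^2(\bR;\overline\cS)$, where $x\in M$ and $y\in N$ act on the
fiber at $t$ through $\theta_t(x)$ and $\theta_t'(y)$. Define, for almost all $t$,
\begin{align*}
(V_0\xi)(t)&:=p(t)^{1/2}\,v\Delta_\sigma^{it}\xi,&
(W_0\eta)(t)&:=p(t)^{1/2}\,(w_\rho\Delta'^{it}\eta)u_t^*,\\
(V_1\eta)(t)&:=|q(t)|^{1/2}\,\bar w\Delta_{\sigma'}^{it}\eta,&
(W_1\xi)(t)&:=q(t)|q(t)|^{-1/2}\,(\bar v\Delta^{it}\xi)u_t'^*.
\end{align*}
We have $\Delta_\sigma^{it}(\xi x)=(\Delta_\sigma^{it}\xi)\theta_t(x)$ and
$\Delta^{it}(x\xi)=\theta_t(x)\Delta^{it}\xi$, and likewise for $N$. So the four maps are modular
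as claimed. The statements on norms hold because $p$ and $|q|$ are probability densities and
$u_t^*u_t=s(\rho)$. Moving the cocycles to the other side of the inner product and using
\eqref{F-2.1}, we get
\begin{align*}
\<W_0\eta,V_0\xi\>&=\int_\bR p(t)\<w_\rho\Delta'^{it}\eta,v\Delta^{it}\xi\>\,dt,\\
\<V_1\eta,W_1\xi\>&=\int_\bR q(t)\<\bar w\Delta'^{it}\eta,\bar v\Delta^{it}\xi\>\,dt.
\end{align*}
Now \eqref{F-4.1} follows from \eqref{F-3.1} and \eqref{F-3.5}.
\end{proof}

\subsection{Fock space}

We use the Fock space of a correspondence, as in \cite{Sh2}. Let $\cA:=M\oplus N$, and let
$e_M,e_N$ be the units of the two summands. Regard $\cG:=(\cG_0\oplus\cG_1)^{\oplus n}$ as an
$\cA$-$\cA$ correspondence. Extend $V_0,V_1,W_0,W_1$ by zero to $L^2(\cA)=L^2(M)\oplus L^2(N)$,
and let $V_{0j},V_{1j},W_{0j},W_{1j}:L^2(\cA)\to\cG$ be their copies in the $j$th summand. With
relative tensor products over $\cA$, put
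$$
\cF:=L^2(\cA)\oplus\cG\oplus(\cG\otimes_\cA\cG)\oplus\cdots,
$$
and let $\Pi$ be the projection onto $L^2(\cA)$. We identify $\cA$ with its left action on $\cF$.

A right modular $V:L^2(\cA)\to\cG$ and a left modular $W:L^2(\cA)\to\cG$ give the creation
operators $\ell(V):=V\otimes1$ on $\cF=L^2(\cA)\otimes_\cA\cF$ and $r(W):=1\otimes W$ on
$\cF=\cF\otimes_\cA L^2(\cA)$. The former commutes with the right action of $\cA$, and the latter
with the left action. Moreover, $\ell(V)^*\ell(\tilde V)=V^*\tilde V\otimes1$,
$r(W)^*r(\tilde W)=1\otimes W^*\tilde W$, and
\begin{align}\label{F-4.2}
[r(W),\ell(V)]=0,\qquad[r(W)^*,\ell(V)]=W^*V\Pi.
\end{align}
Indeed, on $\cG^{\otimes k}$ with $k\ge1$ both products in the second commutator equal
$V\otimes1\otimes W^*$, while $r(W)^*$ vanishes on $L^2(\cA)$.

Let $Q$ be a von Neumann algebra on $\cF$ that contains $\cA$ and commutes with the right action.
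Then $E(x):=\Pi x\Pi$ defines a normal conditional expectation of $Q$ onto $\cA$. Suppose that
$U_j\in Q$ satisfy $U_j^*U_j=e_M$ and $U_jU_j^*\le e_N$. Set
\begin{align}\label{F-4.3}
P:=e_NQe_N,\qquad E_0(x):=E(x)\in N,\qquad E_j(x):=E(U_j^*xU_j)\in M\qquad(x\in P).
\end{align}
These channels are lossless. A right inverse of $E_0$ is the inclusion of $N$ in $P$, and one of
$E_j$ is $x\mapsto U_jxU_j^*+\sigma(x)(e_N-U_jU_j^*)$. The vectors $\xi_{\rho'}$ and
$U_j\xi_\rho$ represent $\rho'\circ E_0$ and $\rho\circ E_j$, respectively.

\subsection{Theorems}

For $\delta\ge0$, $b\ge1$ and $n\in\bN$ write
$$
\err(\delta;b,n):=\sqrt{2\delta/b}+3e^{b/2}n^{-1/4}.
$$
Given $\delta\ge0$ and $\eps,\lambda\in(0,1)$, the choice
$b:=1+2\delta(1-\lambda)^{-2}\eps^{-2}$ and $n:=\lceil e^{2b}(3/(\lambda\eps))^4\rceil$ yields
\begin{align}\label{F-4.4}
\err(\delta;b,n)<\eps,\qquad
\log n\le\frac{4\delta}{(1-\lambda)^2\eps^2}+4\log\frac3{\lambda\eps}+3.
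\end{align}
So the next theorem, with $\lambda=1/2$, gives \eqref{F-1.2}.

\begin{thm}\label{T-4.2}
Let $\Phi:N\to M$ be a channel and $\sigma$ a normal state on $M$, with $\sigma$ and
$\sigma\circ\Phi$ faithful. For every $b\ge1$ and $n\in\bN$ there are a von Neumann algebra $P$
and lossless channels $E_0:P\to N$ and $E_1,\dots,E_n:P\to M$ such that
$$
d\Biggl(\rho\circ\Phi\circ E_0,\ \frac1n\sum_{j=1}^n\rho\circ E_j\Biggr)\le\err(\delta(\rho);b,n)
$$
for every normal state $\rho$ with $D(\rho\|\sigma)<+\infty$.
\end{thm}

\begin{proof}
Take the kernel of Example \ref{E-3.5}\,(1) and put $\alpha:=\Lambda^{1/2}n^{-1/4}$. By
\eqref{F-3.7} it suffices to prove the bound $\sqrt{2\gamma\delta(\rho)}+2\alpha$. If
$\alpha\ge1$, any lossless channels will do, for instance slice maps on $M\overline\otimes N$.
So let $\alpha<1$, and define
$$
X_j:=\ell(V_{0j})+\alpha\,\ell(V_{1j})^*,\qquad Y_j:=n^{-1/2}r(W_{0j})+\alpha\,r(W_{1j})^*.
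$$
Let $Q$ be generated by $\cA$ and $X_1,\dots,X_n$. It does not depend on $\rho$. Different
summands of $\cG$ are orthogonal, so \eqref{F-4.2} and \eqref{F-4.1} give $[Y_k,X_j]=0$ and
$$
[Y_k^*,X_j]=\delta_{jk}\bigl(n^{-1/2}W_0^*V_0-\alpha^2V_1^*W_1\bigr)\Pi=0.
$$
Thus every $Y_k$ lies in the commutant of $Q$.

We will use the following observation twice. Suppose that $Z=Ze$ is within $\alpha$ in norm of a
partial isometry with initial projection $e$. Then $(1-\alpha)e\le|Z|\le(1+\alpha)e$. Hence the
polar part of $Z$ has initial projection $e$ and is within $\alpha$ of $Z$.

First, $X_j=e_NX_je_M$ and $\ell(V_{0j})^*\ell(V_{0j})=e_M$. So the polar part $U_j\in Q$ of $X_j$
satisfies $U_j^*U_j=e_M$, $U_jU_j^*\le e_N$ and $\|U_j-X_j\|\le\alpha$. Define $P,E_0,\dots,E_n$
by \eqref{F-4.3}.

Second, let $e$ be the right action of $s(\rho')$ on $\cF$, and consider the column
$Y:=(Y_j)_j:\cF\to\cF^{\oplus n}$. The column $(n^{-1/2}r(W_{0j}))_j$ is a partial isometry with
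initial projection $e$. The column $(r(W_{1j})^*)_j$ is a contraction, because the contractions
$r(W_{1j})$ have orthogonal ranges. So the polar part $\tilde Y$ of $Ye$ satisfies
$\tilde Y^*\tilde Y=e$ and $\|\tilde Y-Ye\|\le\alpha$. It intertwines the action of $Q$ on $\cF$
with the diagonal action on $\cF^{\oplus n}$.

Consequently, the two states in the theorem are represented in $\cF^{\oplus n}$ by
$\tilde Y\xi_{\rho'}$ and $n^{-1/2}(U_j\xi_\rho)_j$. These vectors are within $\alpha$ of
$$
Y\xi_{\rho'}=n^{-1/2}(W_{0j}\xi_{\rho'})_j\quad\mbox{and}\quad
n^{-1/2}(X_j\xi_\rho)_j=n^{-1/2}(V_{0j}\xi_\rho)_j,
$$
respectively. By \eqref{F-4.1} and \eqref{F-3.6}, the squared distance of the last two vectors is
$$
\|W_0\xi_{\rho'}-V_0\xi_\rho\|^2=2-2g\le2\gamma\delta(\rho).
$$
The triangle inequality completes the proof.
\end{proof}

For $n=1$ the operators $X_j$ are no longer close to isometries, and we use the following lemma
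instead.

\begin{lemma}\label{L-4.3}
Let $S,S'$ be commuting bounded self-adjoint operators, $c>0$, and
$h(s):=\max\{-1,\min\{1,s/c\}\}$. For all vectors $\xi,\xi'$,
$$
\|h(S)\xi-h(S')\xi'\|\le c^{-1}\bigl(\|S\xi-S'\xi'\|+\|S\xi'-S'\xi\|\bigr).
$$
\end{lemma}

\begin{proof}
The function $h$ is odd and $c^{-1}$-Lipschitz. By the joint spectral theorem,
$$
\|(h(S)\mp h(S'))(\xi\pm\xi')\|\le c^{-1}\|(S\mp S')(\xi\pm\xi')\|.
$$
The average of the two vectors on the left is $h(S)\xi-h(S')\xi'$. The vectors on the right are
$(S\xi-S'\xi')\pm(S\xi'-S'\xi)$.
\end{proof}

\begin{thm}\label{T-4.4}
For every $\eps\in(0,1)$ there is a $\delta_0(\eps)>0$ with the following property. For all
$M,N,\Phi,\sigma$ as in Theorem \ref{T-4.2} there are a von Neumann algebra $P$ and lossless
channels $E_0:P\to N$, $E_1:P\to M$ such that
$$
d(\rho\circ\Phi\circ E_0,\ \rho\circ E_1)\le\eps\qquad
\mbox{whenever $\delta(\rho)\le\delta_0(\eps)$}.
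$$
\end{thm}

\begin{proof}
Put $\beta:=(\eps^2/6)^3$ and $c:=\beta^{2/3}$. Fix a Gaussian kernel with
$\Lambda^2\le1+\beta^2/2$, and set $\delta_0(\eps):=\beta^2/(4\gamma)$. If
$\delta(\rho)\le\delta_0(\eps)$, then \eqref{F-3.6} gives
\begin{align}\label{F-4.5}
2-2g\le1+\Lambda^2-2g\le\beta^2.
\end{align}
Take $n=1$ and define
$$
V:=V_0+V_1,\quad W:=W_0+\Lambda W_1,\quad S:=\ell(V)+\ell(V)^*,\quad S':=r(W)+r(W)^*.
$$
The operator $W^*V=T_p+T_p^*$ is self-adjoint. By \eqref{F-4.2}, $S'$ therefore commutes with the
von Neumann algebra $Q$ generated by $\cA$ and $S$. By \eqref{F-4.1} and \eqref{F-4.5}, the vectors
$$
S\xi_\rho-S'\xi_{\rho'}=V_0\xi_\rho-W_0\xi_{\rho'},\qquad
S\xi_{\rho'}-S'\xi_\rho=V_1\xi_{\rho'}-\Lambda W_1\xi_\rho
$$
both have norm at most $\beta$.

The isometry $\ell(V)$ raises the degree in $\cF$, so it is a multiple of the unilateral shift.
Hence $S$ is injective, and its distribution in the vector $\xi_\rho\in\ker\ell(V)^*$ is the
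semicircle law $\mu_{\rm sc}$ on $[-2,2]$. Since $Se_M=e_NS$, the operator
$U_1:=\mathrm{sgn}(S)e_M$ satisfies $U_1^*U_1=e_M$ and $U_1U_1^*=e_N$. Define $P,E_0,E_1$ by
\eqref{F-4.3}. The density of $\mu_{\rm sc}$ is at most $1/\pi$, so with $h$ as in Lemma
\ref{L-4.3},
\begin{align}\label{F-4.6}
\|U_1\xi_\rho-h(S)\xi_\rho\|^2=\int(1-|h|)^2\,d\mu_{\rm sc}\le\frac{2c}{3\pi}<\frac c4.
\end{align}
Now \eqref{F-2.3} with $k=h(S')$ and Lemma \ref{L-4.3} show that the squared Bures distance is at
most
$$
2\|U_1\xi_\rho-h(S')\xi_{\rho'}\|\le\sqrt c+4\beta/c=5\beta^{1/3}=\tfrac56\eps^2.\qedhere
$$
\end{proof}

\begin{remark}\rm
If $\pi$ is a right inverse of $E_1$, then $E_0\circ\pi$ recovers $\rho$ from $\rho\circ\Phi$
within $\eps$. So Theorem \ref{T-4.4} contains a qualitative form of universal approximate
recovery. It says in addition that, after the lossless encoding $E_0$, the output family is close
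to a family that is \emph{exactly} equivalent to the input family. The proof gives
$\log(1/\delta_0(\eps))=O(\eps^{-12})$, which we have not tried to optimize.
\end{remark}

\section{Matrix algebras with a reference system}

The algebra $P$ above is in general infinite-dimensional even if $M$ and $N$ are matrix algebras.
In this section we replace the creation operators by Gaussian block matrices, following the idea
of \cite{Sh1}.

All Hilbert spaces are now finite-dimensional, and states are density matrices. Let
$\Psi:\cB(\cH)\to\cB(\cK)$ be completely positive and trace-preserving. Let $\sigma$ be a state on
$\cH$ such that $\sigma$ and $\sigma':=\Psi(\sigma)$ are invertible. For a Hilbert space $R$ and a
state $\rho$ on $R\otimes\cH$, put
$$
\rho':=(\id_R\otimes\Psi)(\rho),\qquad
\delta(\rho):=D(\rho\|\rho_R\otimes\sigma)-D(\rho'\|\rho_R\otimes\sigma').
$$
We may assume that $\rho_R$ is invertible. Then Section 3 applies to the adjoint of
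$\id_R\otimes\Psi$ and the state $\rho_R\otimes\sigma$. Tensor factors $1_R$ are omitted.

\begin{lemma}\label{L-5.1}
Let $p$ be a kernel. There are operators $x_1,\dots,x_m:\cH\to\cK$ and numbers $t_1,\dots,t_m>0$,
depending only on $\Psi,\sigma,p$, such that
\begin{align}\label{F-5.1}
\sum_ax_a^*x_a=1,\qquad\sum_at_ax_ax_a^*=1,
\end{align}
and such that for all $R$ and $\rho$ there are $y_a:R\otimes\cH\to R\otimes\cK$ with
\begin{align}\label{F-5.2}
\sum_ay_ay_a^*\le1,\qquad\sum_at_a^{-1}y_a^*y_a\le\Lambda^2,\qquad T_p\xi=\sum_ax_a\xi y_a^*.
\end{align}
\end{lemma}

\begin{proof}
Write $\Psi=\sum_lK_l(\cdot)K_l^*$, and put $K_l(z):=\sigma'^{-z}K_l\sigma^z$ and
$L_l(z):=\rho'^{-z}K_l\rho^z$. For $t\in\bR$,
\begin{align}\label{F-5.3}
\sum_lK_l(it)^*K_l(it)=1,\qquad\sum_lK_l(\tfrac12+it)K_l(\tfrac12+it)^*=1,
\end{align}
and the corresponding sums for $L_l$ are at most $1$. We have
$C_\rho^*\xi=(\id_R\otimes\Psi)(\xi\rho^{1/2})\rho'^{-1/2}$. The powers of $\rho_R$ cancel in
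\eqref{F-3.4}, so that
$$
T(z)\xi=\sum_lK_l(z)\,\xi\,L_l(\tfrac12-\bar z)^*.
$$

Let $\cX$ be the span of all $K_l(z)$, with the Hilbert--Schmidt inner product. By analyticity
$\cX$ is already spanned by the values on any vertical segment. Hence the operators
\begin{align*}
\Gamma_0&:=\int_\bR p(t)\sum_l|K_l(it)\>\<K_l(it)|\,dt,\\
\Gamma_1&:=\int_\bR|q(t)|\sum_l|K_l(\tfrac12+it)\>\<K_l(\tfrac12+it)|\,dt
\end{align*}
are positive definite on $\cX$. Diagonalizing $\Gamma_0^{-1/2}\Gamma_1\Gamma_0^{-1/2}$, we find a
basis $(x_a)$ of $\cX$ and $t_a>0$ with $\Gamma_0=\sum_a|x_a\>\<x_a|$ and
$\Gamma_1=\sum_at_a|x_a\>\<x_a|$. Then \eqref{F-5.1} follows from \eqref{F-5.3}.

Expand $K_l(z)=\sum_ac_{la}(z)x_a$. The formulas for $\Gamma_0$ and $\Gamma_1$ say that the
vector-valued functions $(c_{la}(it))_l$, $1\le a\le m$, are orthonormal for $p(t)\,dt$, and that
the functions $t_a^{-1/2}(c_{la}(\frac12+it))_l$ are orthonormal for $|q(t)|\,dt$. Define
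$$
y_a^*:=\int_\bR p(t)\sum_lc_{la}(it)L_l(\tfrac12+it)^*\,dt
=\Lambda\int_\bR q(t)\sum_lc_{la}(\tfrac12+it)L_l(it)^*\,dt.
$$
The second equality is Cauchy's theorem, as $c_{la}(z)L_l(\frac12-\bar z)^*$ is entire and
bounded on the strip. The first expression gives the formula for $T_p$. Bessel's inequality,
applied to the first expression and to the adjoint of the second, gives
\begin{align*}
\sum_a\|y_a^*\eta\|^2&\le\int_\bR p(t)\sum_l\|L_l(\tfrac12+it)^*\eta\|^2\,dt\le\|\eta\|^2,\\
\sum_at_a^{-1}\|y_a\zeta\|^2&\le\Lambda^2\int_\bR|q(t)|\sum_l\|L_l(it)\zeta\|^2\,dt
\le\Lambda^2\|\zeta\|^2
\end{align*}
for $\eta\in R\otimes\cK$ and $\zeta\in R\otimes\cH$.
\end{proof}

\begin{thm}\label{T-5.2}
Let $\Psi$ and $\sigma$ be as above.
\begin{itemize}
\item[(1)] For every $b\ge1$ and $n\in\bN$ there are states $\tau,\tau'$ on finite-dimensional
spaces $\cE,\cE'$ and isometries $U_1,\dots,U_n:\cH\otimes\cE\to\cK\otimes\cE'$ such that
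$$
d\Biggl(\rho'\otimes\tau',\ \frac1n\sum_{j=1}^nU_j(\rho\otimes\tau)U_j^*\Biggr)
\le\err(\delta(\rho);b,n)
$$
for every $R$ and every state $\rho$ on $R\otimes\cH$.
\item[(2)] For every $\eps\in(0,1)$ there are such $\tau,\tau'$ and a single isometry $U$ with
$d(\rho'\otimes\tau',U(\rho\otimes\tau)U^*)\le\eps$ for all $R$ and $\rho$ satisfying
$\delta(\rho)\le\delta_0(\eps)$.
\end{itemize}
\end{thm}

\begin{proof}
{\it Step 1: The random matrices.}\enspace
Fix a kernel, $n\in\bN$ and $\kappa>0$, and take $x_a,t_a,y_a$ from Lemma \ref{L-5.1}. For
$L,\nu\in\bN$ and $k\in\bN^m$ put $\nu_k:=\lceil\nu\prod_a(\kappa t_a)^{-k_a}\rceil$. With $e_a$
the $a$th unit vector, $\nu_k/\nu_{k+e_a}\to\kappa t_a$ as $\nu\to\infty$. Let
$$
\cE:=\bigoplus_{k\in\{1,\dots,L\}^m}\bC^{\nu_k},\qquad
\cE':=\Biggl(\bigoplus_{k\in\{1,\dots,L+1\}^m}\bC^{\nu_k}\Biggr)\oplus(\cH\otimes\cE).
$$
Let $\tau$ and $\tau'$ be the scalars $(L^m\nu_k)^{-1}$ and $((L+1)^m\nu_k)^{-1}$ on the $k$th
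block, with $\tau'=0$ on the last summand. Below, $o(1)$ refers to $L\to\infty$ with $\nu=\nu(L)$
growing sufficiently fast, and it is uniform in $R$ and $\rho$.

For $j\le n$, $a\le m$ and $k\in\{1,\dots,L\}^m$, let $G_{jak}$ be independent random matrices
from the block $k$ of $\cE$ to the block $k+e_a$ of $\cE'$, with independent centered complex
Gaussian entries of variance $1/\nu_{k+e_a}$. On the respective blocks,
$\bE G_{jak}^*G_{jak}=1$ and $\bE G_{jak}G_{jak}^*=\nu_k/\nu_{k+e_a}$. Define
$$
X_j:=\sum_{a,k}x_a\otimes G_{jak},\qquad
Y_j:=n^{-1/2}\sum_{a,k}(\nu_{k+e_a}/\nu_k)^{1/2}\,y_a\otimes G_{jak},
$$
and let $Y:=(Y_1,\dots,Y_n)$ be the row. By \eqref{F-5.1} and \eqref{F-5.2},
\begin{equation}\label{F-5.4}
\begin{aligned}
\bE X_j^*X_j&=1,&\qquad\bE X_jX_j^*&\le\kappa+o(1),\\
\bE YY^*&\le1,&\bE Y^*Y&\le\Lambda^2/(n\kappa)+o(1).
\end{aligned}
\end{equation}
Put $\xi:=(\rho\otimes\tau)^{1/2}$ and $\xi':=(\rho'\otimes\tau')^{1/2}$. We have
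$$
\bE\,\Tr G_{jak}^*\tau'^{1/2}G_{jak}\tau^{1/2}=(L(L+1))^{-m/2}(\nu_k/\nu_{k+e_a})^{1/2}.
$$
Summing over $a,k$ and using the formula for $T_p$ in \eqref{F-5.2}, we obtain
\begin{align}\label{F-5.5}
n^{-1/2}\sum_j\Re\bE\,\Tr Y_j^*\xi'X_j\xi=\Bigl(\frac L{L+1}\Bigr)^{m/2}g=g+o(1).
\end{align}
Write $X_j=U_j|X_j|$ with an isometry $U_j$, where $\ker X_j$ is sent by a fixed isometry into the
part of $\cK\otimes\cE'$ given by the last summand. The random isometries $U_j$ do not depend on
$R$ or $\rho$. Let $d_\rho$ be the random Bures distance between $\rho'\otimes\tau'$ and
$\frac1n\sum_jU_j(\rho\otimes\tau)U_j^*$.

\smallskip
{\it Step 2: The estimate for} (1).\enspace
Take the kernel of Example \ref{E-3.5}\,(1) and $\kappa:=\Lambda/\sqrt n$, so that
$\Lambda^2/(n\kappa)=\kappa$. If $Z=\sum_\mu z_\mu Z_\mu$ with fixed matrices $Z_\mu$ and
independent standard complex Gaussians $z_\mu$, then Wick's formula gives
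\begin{align}\label{F-5.6}
\bE(Z^*Z-\bE Z^*Z)^2=\sum_\mu Z_\mu^*(\bE ZZ^*)Z_\mu\le\|\bE ZZ^*\|\,\bE Z^*Z.
\end{align}
Since $(s-1)^2\le(s^2-1)^2$ for $s\ge0$, \eqref{F-5.4} and \eqref{F-5.6} yield
$$
\bE\|(X_j-U_j)\xi\|_2^2=\bE\,\Tr\xi^2(|X_j|-1)^2\le\kappa+o(1).
$$
Extend the row $Y$ to $\hat Y:=(Y,(1-\bE YY^*)^{1/2})$, and write $\hat Y=|\hat Y^*|\tilde Y$ with
$\tilde Y\tilde Y^*=1$. Then $\hat Y\hat Y^*-1=YY^*-\bE YY^*$. So \eqref{F-5.6} for $Z=Y^*$ gives
in the same way $\bE\|\xi'(\hat Y-\tilde Y)\|_2^2\le\kappa+o(1)$.

The two states to be compared are $ZZ^*$ for $Z=\xi'\tilde Y$ and for
$Z=n^{-1/2}(U_1\xi,\dots,U_n\xi,0)$. By \eqref{F-5.4} and \eqref{F-5.5},
$$
\bE\|\xi'\hat Y-n^{-1/2}(X_1\xi,\dots,X_n\xi,0)\|_2^2=2-2g+o(1).
$$
The triangle inequality, \eqref{F-3.6} and \eqref{F-3.7} now show that
\begin{align}\label{F-5.7}
(\bE d_\rho^2)^{1/2}\le\sqrt{2-2g}+2\sqrt\kappa+o(1)
\le\sqrt{2\delta(\rho)/b}+2\sqrt2\,e^{b/2}n^{-1/4}+o(1).
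\end{align}

\smallskip
{\it Step 3: The estimate for} (2).\enspace
Take $n=\kappa=1$ and the kernel, $\beta$, $c$ and $h$ from the proof of Theorem \ref{T-4.4}, and
drop the index $j$. Consider the Hilbert--Schmidt operators on
$R\otimes((\cH\otimes\cE)\oplus(\cK\otimes\cE'))$, and regard $\xi,\xi'$ as diagonal blocks. Let
$S$ be left multiplication by $X+X^*$, and let $S'$ be right multiplication by $Y+Y^*$. They
commute. By \eqref{F-5.4}, \eqref{F-5.5} and \eqref{F-4.5}, both
$$
\bE\|S\xi-S'\xi'\|_2^2=\bE\|X\xi-\xi'Y\|_2^2\quad\mbox{and}\quad
\bE\|S\xi'-S'\xi\|_2^2=\bE\|\xi'X-Y\xi\|_2^2
$$
are at most $\beta^2+o(1)$.

We claim that, for each $r$, $\bE\,\Tr\xi^2(X^*X)^r$ equals the $r$th Catalan number up to $o(1)$.
By Wick's formula, $\bE(X^*X)^r$ is a sum over the pairings of the factors $X^*$ with the factors
$X$. For fixed $L$ all block sizes are of order $\nu$, so the usual count of free indices shows
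that the crossing pairings contribute $O(\nu^{-2})$. A non-crossing pairing is evaluated by
removing adjacent pairs one after another. A pair $X^*X$ gives $\sum_ax_a^*x_a=1$. At a block $k$
away from the boundary of the box, a pair $XX^*$ gives $\sum_a(\nu_{k-e_a}/\nu_k)x_ax_a^*$, which
is $1+o(1)$ by \eqref{F-5.1}. So each non-crossing pairing contributes $1+o(1)$ in norm on the
blocks at distance more than $r+1$ from the boundary. On the other blocks its contribution is
bounded by \eqref{F-5.4}, and these blocks have total $\tau$-weight $O(1/L)$. This proves the
claim.

The Catalan numbers are the even moments of $\mu_{\rm sc}$, which is determined by its moments.
Hence
$$
\bE\|U\xi-h(S)\xi\|_2^2=\bE\,\Tr\xi^2(1-h(|X|))^2=\int(1-|h|)^2\,d\mu_{\rm sc}+o(1).
$$
Using \eqref{F-2.3}, Lemma \ref{L-4.3} and \eqref{F-4.6} as in Theorem \ref{T-4.4}, we get
\begin{align}\label{F-5.8}
\bE d_\rho^2\le\sqrt c+4\beta/c+o(1)=\tfrac56\eps^2+o(1).
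\end{align}

\smallskip
{\it Step 4: Removing the randomness.}\enspace
Fix $L$ and $\nu$ so large that \eqref{F-5.7}, respectively \eqref{F-5.8}, is better than the
asserted bound by a positive margin independent of $R$ and $\rho$. Round $(U_1,\dots,U_n)$ to a
finite net in the compact set of $n$-tuples of isometries. This changes every $d_\rho$ by at most
the mesh of the net, so we may assume that the tuple takes finitely many values. Tensor both $\tau$
and $\tau'$ with the diagonal state given by the distribution of that value, and let the
isometries be controlled by this new register. By \eqref{F-2.4} the resulting squared distance
equals $\bE d_\rho^2$.
\end{proof}

\section{State redistribution and a direct sum theorem}

Let $\psi$ be a pure state of finite-dimensional systems $RABC$, and write
$$
I(R:C|B):=D(\psi_{RBC}\|\psi_R\otimes\psi_{BC})-D(\psi_{RB}\|\psi_R\otimes\psi_B).
$$
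Alice holds $AC$ and Bob holds $B$. In a \emph{redistribution protocol with $n$ messages} they also
share a finite-dimensional entangled state. Alice performs a local operation and sends a classical
message $j\in\{1,\dots,n\}$, and Bob performs a local operation depending on $j$. At the end Alice
holds $A$ and Bob holds $BC$. The \emph{error} is the Bures distance between the final state of
$RABC$ and $\psi$. Let $c_\eps(\psi)$ be the least $\log n$ for which the error can be made at most
$\eps$. By superdense coding, the message can be replaced by $\lceil\frac12\log_2n\rceil$ qubits.

\begin{thm}\label{T-6.1}
For all $b\ge1$ and $n\in\bN$ there is a redistribution protocol for $\psi$ with $n$ messages and
error at most $\err(I(R:C|B);b,n)$. In particular, for all $\eps,\lambda\in(0,1)$,
\begin{align}\label{F-6.1}
c_\eps(\psi)\le\frac{4\,I(R:C|B)}{(1-\lambda)^2\eps^2}+4\log\frac3{\lambda\eps}+3.
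\end{align}
Moreover, $c_\eps(\psi)=0$ if $I(R:C|B)\le\delta_0(\eps)$.
\end{thm}

\begin{proof}
Let $\cH$ and $\cK$ be the supports of $\psi_{BC}$ and $\psi_B$. Apply Theorem \ref{T-5.2} to the
partial trace over $C$, with $\sigma=\psi_{BC}$ and $\rho=\psi_{RBC}$. Then
$\delta(\rho)=I(R:C|B)$.

Let $\phi\in\tilde\cE\otimes\cE$ and $\phi'\in\tilde\cE'\otimes\cE'$ purify $\tau$ and $\tau'$,
with $\tilde\cE$ sufficiently large. The parties share $\phi'$, Bob holding $\cE'$. Then
$\psi\otimes\phi'$ purifies $\psi_{RB}\otimes\tau'$, and Alice holds the whole purifying system
$AC\tilde\cE'$. The vector
$$
\Theta:=n^{-1/2}\sum_{j=1}^n|j\>\otimes U_j(\psi\otimes\phi)
$$
purifies the state $\frac1n\sum_jU_j(\psi_{RBC}\otimes\tau)U_j^*$ of $RB\cE'$. By Uhlmann's
theorem, Alice can apply an isometry from $AC\tilde\cE'$ to $\bC^n\otimes A\tilde\cE$ after which
the distance of the global state from $\Theta$ is at most the bound in Theorem \ref{T-5.2}. She then
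measures $j$ and sends it. Bob applies a channel that inverts $U_j$, and both discard their
ancillas. These last operations take $\Theta$ exactly to $\psi$, and they do not increase the Bures
distance. Inequality \eqref{F-6.1} follows from \eqref{F-4.4}. The last assertion follows in the same
way from Theorem \ref{T-5.2}\,(2).
\end{proof}

\begin{example}\label{E-6.2}\rm
The leading term in \eqref{F-6.1} is optimal up to a factor of two. Let $A$ and $B$ be trivial,
$\eps^2/2<s<1$, and
$$
\psi=\sqrt{1-s}\,|0,0\>+\sqrt s\,\chi,\qquad\chi:=m^{-1/2}\sum_{k=1}^m|k,k\>.
$$
Then $I(R:C)=2s\log m+O(1)$. Let $\omega$ be the output of a protocol with $n$ messages, so that
$\omega_R=\psi_R$. Before Bob acts, the unnormalized state of $R$ and his system for a given message
is dominated by the sum over all messages, which is a product state. Hence
$\omega\le n\,\psi_R\otimes\ffi$ for some state $\ffi$ on $C$. It follows that
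$\<\chi,\omega\chi\>\le ns/m^2$, while $\<0,0|\omega|0,0\>\le1-s$. Therefore,
$$
1-\tfrac12d(\omega,\psi)^2=\|\omega^{1/2}\psi\|\le1-s+s\sqrt n/m,
$$
and $c_\eps(\psi)\ge2\log m+2\log(1-\eps^2/(2s))$. Let $m\to\infty$ and then $s\searrow\eps^2/2$.
Together with \eqref{F-6.1} this shows that for every $\eps\in(0,1)$,
$$
2\le\limsup_{I(R:C|B)\to\infty}\frac{\eps^2c_\eps(\psi)}{I(R:C|B)}\le4,
$$
where $\psi$ ranges over all pure states of all dimensions.
\end{example}

Let $f$ be a relation between finitely many input pairs $(x,y)$ and outputs. Consider protocols
with shared entanglement in which Alice, given $x$, and Bob, given $y$, exchange $r$ quantum messages
of prescribed lengths. Let $Q_\eps^r(f)$ be the least total number of qubits in such a protocol that
solves $f$ with error probability at most $\eps$ on every input. Let $f^m$ be the problem of solving
$m$ instances of $f$. The following argument is the information cost reduction of Touchette
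\cite{To}, with Theorem \ref{T-6.1} as the compression step.

\begin{cor}\label{C-6.3}
For every relation $f$, all $m,r\in\bN$ and all $\eps,\eta\in(0,1)$,
$$
Q_\eps^r(f^m)\ge\frac{\eta^2m}{16r^2}\biggl(Q_{\eps+\eta}^r(f)-2r\log_2\frac{24r}\eta\biggr).
$$
\end{cor}

\begin{proof}
Take an optimal protocol for $f^m$, with messages of $q_1,\dots,q_r$ qubits. We may assume that its
local operations are isometries and that its shared state is pure. Let $\mu$ be a distribution of
input pairs, and feed the $i$th instance with
$\sum_{x,y}\mu(x,y)^{1/2}|x\>|y\>|x,y\>_{R_i}$.

For each $i$ we obtain a protocol for a single instance. The actual input is placed in position
$i$. The other inputs become part of the shared entanglement, with $R_1,\dots,R_{i-1}$ given to Bob
and $R_{i+1},\dots,R_m$ to Alice. This protocol errs with probability at most $\eps$ under $\mu$.

Let $I_{ki}$ be the conditional mutual information of its $k$th message $C$ and $R_i$, given all
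registers of the receiver. If the receiver is Bob, with register $B$ in the original protocol, the
chain rule gives
$$
\sum_{i=1}^mI_{ki}=\sum_{i=1}^mI(R_i:C|BR_1\cdots R_{i-1})=I(R_1\cdots R_m:C|B)\le q_k\log4.
$$
For messages to Alice the same bound follows from the chain rule in the reverse order.

Choose $b_k,n_k$ as in \eqref{F-4.4}, for the loss $\delta_k:=(q_k\log4)/m$, the error $\eta/r$ and
$\lambda=1/2$. Replace the $k$th message by the protocol of Theorem \ref{T-6.1} for the pure state
reached at that point by the uncompressed protocol. With superdense coding this takes at most
\begin{align}\label{F-6.2}
\frac{16r^2q_k}{\eta^2m}+2\log_2\frac{24r}\eta
\end{align}
qubits. By monotonicity and the triangle inequality, the final state, including $R_i$, moves by at
most $\sum_k\err(I_{ki};b_k,n_k)$ in Bures distance. By concavity of the square root, the average of
this sum over $i$ is at most $\eta':=\sum_k\err(\delta_k;b_k,n_k)<\eta$. So for some $i$ the
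compressed protocol errs with probability at most $\eps+\eta'$ under $\mu$.

Neither $\eta'$ nor the new message lengths depend on $\mu$, and protocols with these lengths can be
mixed using shared randomness. By the minimax theorem, one such protocol errs with probability at most
$\eps+\eta$ on every input. Summing \eqref{F-6.2} over $k$ gives the result.
\end{proof}

\section{Closing remarks}

We have shown that the loss of relative entropy controls the number of lossless channels needed to
simulate a given channel, for a single copy and in arbitrary von Neumann algebras. Several questions
remain. We have not determined the constant between $2$ and $4$ in Example \ref{E-6.2}, the best
threshold $\delta_0(\eps)$, or the right dependence on $r$ in Corollary \ref{C-6.3}. The ancillas in
Theorem \ref{T-5.2} are very large, and it would be useful to know how much entanglement is really
needed. Finally, the relative entropy enters Sections 4 and 5 only through Lemma \ref{L-3.2}. A
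version of that lemma for other standard $f$-divergences would lead to corresponding theorems for them.

\end{document}
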